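\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\newcommand{\xR}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mez}{\tfrac12}

\title[Water waves in a basin with a curved wall]{Nonexistence of regular gravity water waves in a basin with a curved wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

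\begin{abstract}
The gravity water waves system is known to be locally well-posed in a canal and in a rectangular basin. We prove that this theory fails as soon as the vertical wall is curved, for instance in a circular tank. The obstruction is a transport law on the contact line. It holds for every classical solution with Lipschitz surface velocity, and it prevents the horizontal velocity at a curved point of the contact line from changing sign. As a result, generic smooth impulses, however small and however far from the wall, launch no Taylor-stable solution with Lipschitz velocity on any time interval. In the smooth class there is no exception: no nontrivial Taylor-stable datum supported away from the wall has a solution which is smooth at a curved point of the contact line. We also show that compatibility conditions on the data cannot restore the usual theory of small waves in any smooth bounded basin.
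\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $\cO\subset\xR^2$ be a connected open set with $C^\infty$ boundary and let $H>0$. We study an ideal irrotational fluid in the basin with cross-section $\cO$, vertical wall and flat bottom. At time $t$ the fluid fills
\[
\Omega_t=\{(x,y): x\in\cO,\ -H<y<\eta(t,x)\}.
\]
The curve along which the free surface $\Sigma_t=\{y=\eta(t,x)\}$ meets the wall is the \emph{contact line}. With $n$ the outer unit normal of $\cO$, the velocity $v=\nabla_{x,y}\phi$ satisfies
\begin{equation}\label{laplace}
\Delta_{x,y}\phi=0\ \text{ in }\Omega_t,\qquad \partial_n\phi=0\ \text{ on the wall},\qquad \partial_y\phi=0\ \text{ on }\{y=-H\}.
\end{equation}
Let $\psi$, $V$, $B$ be the traces on $\Sigma_t$ of $\phi$, $\nabla_x\phi$, $\partial_y\phi$. Then
\begin{equation}\label{gradpsi}
\nabla\psi=V+B\nabla\eta,\qquad G(\eta)\psi=B-V\cdot\nabla\eta,
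\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator. The Zakharov/Craig--Sulem system can be written
\begin{equation}\label{ww}
\left\{
\begin{aligned}
\partial_t\eta+V\cdot\nabla\eta&=B,\\
\partial_t\psi+V\cdot\nabla\psi&=\mez(|V|^2+B^2)-g\eta,
\end{aligned}\right.
\end{equation}
with $g>0$. The second equation is Bernoulli's law $\partial_t\phi+\mez|v|^2+g\eta=0$ on $\Sigma_t$. The Taylor coefficient, that is, the downward derivative of the pressure at the surface, is $a=g+(\partial_t+V\cdot\nabla)B$.

For $\cO=\xR^2$ the Cauchy problem is well understood; see \cite{Lannes}. Alazard, Burq and Zuily \cite{ABZ1,ABZ2} solved it for
\begin{equation}\label{class}
(\eta,\psi,B,V)\in H^{s+\frac12}\times H^{s+\frac12}\times H^s\times H^s,\qquad s>2,
\end{equation}
and in the uniformly local version of this space. The threshold $s>2$ makes the velocity Lipschitz. This is also the level of the uniqueness and continuation theorems of Ifrim, Pineau, Tataru and Taylor \cite{IPTT}. By reflection across the walls, \cite{ABZ2} derives a Cauchy theory in a canal and in a rectangular basin.

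Nguyen \cite{Nguyen} asked whether $\xR^2$ is a legitimate substitute for a bounded container. He proved that, among solutions bounded in the uniformly local class, a change of the data at distance $R$ has an effect $O(R^{-N})$ for every $N$. For a large rectangle this answers the question. For another container, one first needs a solution in that container. The results known to us on contact with a solid boundary concern other situations. They include acute contact and angled crests in two dimensions (Kinsey--Wu \cite{KW}, Wu \cite{Wu}, Agrawal \cite{Agrawal}), a priori estimates for gently sloping beaches (de Poyferr\'e \cite{Poyferre}), and two-dimensional capillary waves with small contact angles (Ming--Wang \cite{MW}). This leaves open the most familiar configuration:

\medskip
\noindent(Q) \emph{Does the Cauchy theory of the rectangular basin extend to a basin whose vertical wall is curved, such as a circular tank?}
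\medskip

One might expect so, since the linearized problem separates variables and has smooth global solutions. We prove that the answer is negative for every curved wall.

\subsection{Main results}

\begin{nota}
We denote by $s$ the arc length on $\partial\cO$, by $\tau$ the unit tangent and by $\kappa$ the curvature, so that $\partial_sn=\kappa\tau$ and $\partial_s\tau=-\kappa n$. A point of $\partial\cO$ is \emph{curved} if $\kappa\neq0$ there. A \emph{curved arc} is a connected open set of curved points. On $\partial\cO$ we have $V\cdot n=0$, and we write
\[
V=u\,\tau,\qquad \nabla\eta=\sigma\,\tau+m\,n .
\]
Thus $u$ is the horizontal velocity on the contact line, $\sigma$ is the slope of that line, and $m=0$ means that the surface meets the wall at a right angle. A \emph{particle} is a curve $x(t)\in\partial\cO$ with $\dot x=V(t,x)$. The operators $\nabla$ and $\Delta$ without index act in $x$.
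\end{nota}

\begin{defi}\label{defi}
1. A \emph{classical solution} on $[0,T]$, $T>0$, is a pair $(\eta,\phi)$ with $\eta>-H$ which is $C^1$ in all variables up to the boundary and satisfies \eqref{laplace} and \eqref{ww}.

2. It is \emph{Lipschitz near} $x_0\in\partial\cO$ if, for some disc $\cD$ centered at $x_0$, the Lipschitz constant $\Lambda(t)$ of $(V,B)(t,\cdot)$ on $\overline\cO\cap\cD$ belongs to $L^1(0,T)$.

3. It is \emph{Taylor-stable near} $x_0$ if, for some $c>0$, the function $B(t,x(t))+(g-c)t$ is nondecreasing along all particles near $x_0$. When $B$ is $C^1$, this says that $a\ge c$.

4. It is \emph{smooth near} $x_0$ if $\eta$ and $\phi$ are $C^\infty$ up to the boundary in a neighborhood of the points $(t,x_0,\eta(t,x_0))$, $t\in[0,T]$.
\end{defi}

A classical solution which is bounded in the space \eqref{class} over $\cO$ is Lipschitz near every point. Our first theorem is a rigidity property of all such solutions, whatever their amplitude.

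\begin{theo}\label{main}
Let $x_0$ be a curved point and let $(\eta,\phi)$ be a classical solution on $[0,T]$ which is Lipschitz near $x_0$. Assume that $u(t_0,x_0)=0$ or $m(t_0,x_0)=0$ for one time $t_0$. Then
\[
V(t,x_0)=0\qquad\text{for all }t\in[0,T].
\]
If the solution is Taylor-stable near $x_0$, then also $\nabla\eta(t,x_0)=0$ for all $t\in[0,T]$.
\end{theo}

In particular, $t\mapsto u(t,x_0)$ either never vanishes or vanishes identically. The water cannot move back and forth along a curved wall. This rules out most data.

\begin{coro}\label{coro}
Let $\Gamma$ be a curved arc. Call a classical solution \emph{regular} if it is Lipschitz and Taylor-stable near each point of $\Gamma$.

$(i)$ Let $(\eta^0,\psi^0)$ be the initial value of a regular solution. If $\partial_n\eta^0=0$ on $\Gamma$, or if $V(0,\cdot)=0$ on $\Gamma$, then $\eta^0$, $\psi^0$ and $G(\eta^0)\psi^0$ are constant on $\Gamma$.

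$(ii)$ Let $\cO$ be bounded and let $\mathcal B\Subset\cO$ be any disc. There is a closed subspace $\mathcal E\subset C_0^\infty(\mathcal B)$ of infinite codimension such that, for $\psi^0\in C_0^\infty(\mathcal B)\setminus\mathcal E$, the datum $(0,\psi^0)$ has no regular solution on any time interval.
\end{coro}

Symmetric data, such as radial data in a disc, escape this corollary. They do not escape the next theorem.

\begin{theo}\label{smooth}
Let $x_0$ be a curved point and let $(\eta,\phi)$ be a classical solution on $[0,T]$ which is smooth near $x_0$, with $a(0,x_0)>0$. If $\eta(0,\cdot)$ and $\psi(0,\cdot)$ are constant in a neighborhood of $x_0$, then the datum is the state of rest: $\eta(0,\cdot)$ is constant in $\cO$ and $v(0,\cdot)=0$ in $\Omega_0$.
\end{theo}

One could hope to save the theory by restricting the data to some nonlinear set defined by compatibility conditions. The following theorem puts no condition on the data at the wall. It shows that no such set carries the usual theory of small waves. Its second part uses the assumption
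\begin{equation}\tag{S}\label{S}
\parbox{0.8\textwidth}{no nonconstant Neumann eigenfunction of $\cO$ has zero tangential derivative at every curved point of $\partial\cO$.}
\end{equation}

\begin{theo}\label{small}
Let $\cO$ be bounded, $K>0$ and $0<\gamma\le1$. There exist $T,\eps_0>0$ with the following property. Let $(\eta,\phi)$ be a classical solution on $[0,T]$ with $\int_\cO\eta(0)\,dx=0$ and
\[
0<\eps:=\|\eta(0)\|_{L^\infty}+\osc\psi(0)\le\eps_0 .
\]

$(a)$ The bound $\|\eta\|_{C^6}+\|\nabla_{t,x,y}\phi\|_{C^5}\le K\eps$, with norms taken in all variables, cannot hold.

$(b)$ If \eqref{S} holds and the solution is Lipschitz near every curved point, then even the bound $\sup_{t\le T}\big(\|\eta(t)\|_{C^1}+\|(V,B)(t)\|_{C^\gamma}\big)\le K\eps$ cannot hold.
\end{theo}

In a rectangle, by contrast, small smooth data with smooth even reflections give solutions obeying such bounds on intervals whose length tends to infinity as $\eps\to0$.

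Part of the obstruction is purely kinematic. It therefore also affects capillary waves with a right contact angle, the setting of Benjamin and Ursell \cite{BU}.

\begin{coro}\label{cap}
Drop the second equation of \eqref{ww} from Definition \ref{defi}. If $(\eta,\phi)$ is Lipschitz near a curved point $x_0$, and $\partial_n\eta=0$ on $\partial\cO$ near $x_0$ for all $t\in[0,T]$, then $u\sigma=0$ on $[0,T]\times\{x_0\}$.
\end{coro}

\begin{rema}
The data in Corollary \ref{coro}$(ii)$ have no visible defect. Their potential is $C^\infty$ up to the boundary, and so is the solution of the linearized problem. Since $\mathcal E$ is a subspace, they can be taken arbitrarily small, and the initial Taylor coefficient is then close to $g$. The same data have smooth solutions in $\xR^2$ and in every rectangle containing $\overline{\mathcal B}$.
\end{rema}

\begin{rema}
Theorem \ref{main} is local and does not involve the bottom. It applies equally to a vertical pile standing in an ocean of any depth. The case in which $u$ and $m$ never vanish does occur, as shown by the steady vortex in an annulus: $\phi=\arg x$ locally and $\eta=-1/(2g|x|^2)$.
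\end{rema}

\begin{rema}
Condition \eqref{S} is a form of Schiffer's problem, which is tied to the Pompeiu problem \cite{BST}. It holds for every noncircular ellipse, by the following classical argument. Suppose that $-\Delta\varphi=k^2\varphi$ with $k>0$, and that $\partial_n\varphi=0$ and $\varphi=c$ on $\partial\cO$. Then $(\Delta+k^2)(1_\cO(\varphi-c))=-k^2c\,1_\cO$ in $\xR^2$. If $c=0$, this gives $\varphi=0$. If $c\ne0$, the Fourier transform of $1_\cO$ vanishes on a circle centered at the origin. For a noncircular ellipse this is impossible, since the zeros form a discrete family of noncircular ellipses. In a disc, the proof of Theorem \ref{small}$(b)$ shows that only radial linear waves can arise as limits.
\end{rema}

\subsection{Interpretation of the results}\label{interp}
1. Consider a smooth solution and follow a particle. Its horizontal acceleration is $-a\nabla\eta$. Since it stays on the wall, we get
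\begin{equation}\label{dyn}
\dot u=-a\sigma,\qquad a\,m=\kappa u^2 .
\end{equation}
For $\kappa=0$, the second relation is the right-angle condition observed in \cite{ABZ2}. For $\kappa\neq0$, it says that the surface must tilt to supply the centripetal force.

The tilt is also prescribed by the kinematic condition, since the surface is carried by an irrotational flow tangent to the wall. This gives
\begin{equation}\label{kin}
\dot m=2\kappa u\sigma+\beta m,\qquad |\beta|\lesssim\|\nabla_{x,y}v\|_{L^\infty}.
\end{equation}
The two prescriptions conflict when $u$ is small. Differentiating \eqref{dyn} gives $\dot m\approx-2\kappa u\sigma$, whereas \eqref{kin} gives $\dot m\approx+2\kappa u\sigma$. Combining them exactly, one finds
\begin{equation}\label{law}
\frac{d}{dt}(mu^2)=\beta\,mu^2 .
\end{equation}
Hence $mu^2=\kappa u^4/a$ can neither reach zero nor leave it. The same conflict of signs occurs at every order of the Taylor expansion at the wall, and this is the source of Theorem \ref{smooth}.

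2. The estimate of \cite{Nguyen} says that distant regions interact weakly. Theorem \ref{smooth} shows that a weak interaction is enough to destroy regularity. A disturbance in the middle of the basin is felt at the wall at once, and smoothness is lost there at once. So in a curved basin the system is not pseudo-local in the sense of singular supports. Moreover, the approximation of a large round basin by $\xR^2$ cannot be justified by comparing two solutions in the class \eqref{class}, since the solution in the basin generally does not belong to it.

3. We do not construct less regular solutions, and their existence remains open. The following formal computation suggests where to look. Write $\phi=\eps\phi_1+\eps^2\phi_2+\cdots$. Then $(\partial_t^2+g\partial_y)\phi_2=Q$ on $\{y=0\}$, and on the contact line $\partial_nQ=2\kappa\,\partial_t(\partial_\tau\phi_1)^2$. For smooth $\phi_2$ the left-hand side would have zero normal derivative. The mismatch calls for a term of size $d^2\log d$, where $d$ is the distance to the contact line, hence for a velocity which is only log-Lipschitz at this order. Weak singularities at the waterline are familiar in formal second-order hydrodynamics; see for instance \cite{Sclavounos}. We know of no earlier rigorous obstruction of this kind for the full equations, nor of an earlier occurrence of \eqref{law}.

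\subsection{Plan of the proof}
For a Lipschitz solution neither $\nabla_{x,y}v$ nor $a$ has a value on the contact line. Section \ref{sec2} establishes \eqref{dyn}--\eqref{law} at this regularity, by blowing up around a particle. Section \ref{sec3} treats the higher orders. The main results are proved in Section \ref{sec4}. Appendix \ref{app} contains three lemmas on harmonic functions near an edge.

\section{The equations of the contact line}\label{sec2}

In this section $(\eta,\phi)$ is a classical solution which is Lipschitz near $x_0\in\partial\cO$. Constants may depend on the solution but not on $t$.

By Lemma \ref{lip}, the velocity $v(t,\cdot)$ is Lipschitz in the fluid near the point $(x_0,\eta(t,x_0))$, with constant $C(1+\Lambda(t))$. We extend it to a full neighborhood of that point by the formula $v(t,\pi x,\min\{y,\eta(t,\pi x)\})$, where $\pi$ is the nearest-point projection onto $\overline\cO$. The extension is continuous in all variables and Lipschitz in $(x,y)$ with constant
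\[
\Lambda_1(t)=C(1+\Lambda(t))\in L^1(0,T).
\]

Let $x(t)$ be a particle which stays close to $x_0$ on some time interval. We evaluate $n,\tau,\kappa,u,\sigma,m,V,B$ along it, and set
\[
X(t)=(x(t),\eta(t,x(t))),\qquad \zeta=\sigma\tau+mn,\qquad \xi=V+B\zeta,\qquad N=(-\zeta,1).
\]
Thus $\zeta$ and $\xi$ are the values of $\nabla\eta$ and $\nabla\psi$ along the particle, and
\begin{equation}\label{frame}
\dot n=\kappa u\,\tau,\qquad\dot\tau=-\kappa u\,n .
\end{equation}
We identify $\xR^2$ with the horizontal plane of $\xR^3$ and put $e=(0,0,1)$.

\begin{prop}\label{edge}
The functions $\sigma$, $m$, $u+B\sigma$ and $Bm$ are absolutely continuous, and for almost every $t$,
\begin{gather}
|\dot m-2\kappa u\sigma|\le C\Lambda_1|m|,\label{e1}\\
\frac{d}{dt}(u+B\sigma)=B\dot\sigma-g\sigma,\label{e2}\\
\frac{d}{dt}(Bm)=B\dot m-gm+\kappa u^2 .\label{e3}
\end{gather}
The absolute continuity of $\sigma,m$ and the inequality \eqref{e1} do not use the second equation of \eqref{ww}.
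\end{prop}

\begin{proof}
\emph{Step 1. Rescaling.} For $\rho>0$, $z\in\xR^2$ and $Z\in\xR^3$ set
\[
v_\rho(t,Z)=\frac{v(t,X(t)+\rho Z)-v(t,X(t))}{\rho},\qquad
\eta_\rho(t,z)=\frac{\eta(t,x(t)+\rho z)-\eta(t,x(t))}{\rho},
\]
and define $\psi_\rho$ in the same way as $\eta_\rho$. The field $v_\rho(t,\cdot)$ is $\Lambda_1(t)$-Lipschitz and vanishes at $0$.

Fix a time $t_0$ and a vector $z$ with $z\cdot n(x(t_0))<0$. For $t$ near $t_0$ and $\rho$ small we have $x(t)+\rho z\in\cO$. Put $\hat v_\rho=(V_\rho,B_\rho)=v_\rho(t,z,\eta_\rho(t,z))$. Subtracting the equations \eqref{ww} at the points $x(t)+\rho z$ and $x(t)$ gives
\begin{align*}
\partial_t\eta_\rho&=B_\rho-V_\rho\cdot\nabla_z\eta_\rho,\\
\partial_t\psi_\rho&=\big(v(t,X)+\tfrac\rho2\hat v_\rho\big)\cdot\hat v_\rho-g\eta_\rho-V_\rho\cdot\nabla_z\psi_\rho .
\end{align*}
As $\rho\to0$ we have, uniformly in $t$,
\[
\eta_\rho\to\zeta\cdot z,\quad\psi_\rho\to\xi\cdot z,\quad\nabla_z\eta_\rho\to\zeta,\quad\nabla_z\psi_\rho\to V+B\zeta,\quad\rho\hat v_\rho\to0 .
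\]
Moreover $|\hat v_\rho|\le C\Lambda_1$. Therefore
\begin{equation}\label{resc}
\partial_t\eta_\rho=N\cdot\hat v_\rho+o(1)\Lambda_1,\qquad
\partial_t\psi_\rho=B\,\partial_t\eta_\rho-g\eta_\rho+o(1)\Lambda_1 .
\end{equation}
The first relation gives $|\partial_t\eta_\rho|\le C\Lambda_1$. So $\zeta\cdot z$ is absolutely continuous near $t_0$, and $\partial_t\eta_\rho$ converges weakly in $L^1$ to $\dot\zeta\cdot z$. We can then pass to the limit in the second relation. Using two independent vectors $z$, we find that $\zeta$ and $\xi$ are absolutely continuous and
\[
\dot\xi=B\dot\zeta-g\zeta .
\]
Since $\xi=(u+B\sigma)\tau+Bm\,n$, this identity and \eqref{frame} give \eqref{e2} and \eqref{e3}.

\emph{Step 2. The limiting field.} Let $t_0$ be an interior time which is a Lebesgue point of $\Lambda_1$ and at which $\zeta$ is differentiable. In the rest of the proof, quantities written without a time are taken at $t_0$. Choose $h_k\downarrow0$. Then choose $\rho_k\downarrow0$ so fast that the modulus of continuity of $\nabla\eta$ at scale $k\rho_k$ is $o(h_k)$. Set
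\[
w_k(Z)=\frac1{h_k}\int_{t_0}^{t_0+h_k}v_{\rho_k}(t,Z)\,dt .
\]
A subsequence converges locally uniformly on $\xR^3$ to a $\Lambda_1(t_0)$-Lipschitz field $w$ with $w(0)=0$. Consider the wedge
\[
W=\{(z,z_3): z\cdot n<0,\ z_3<\zeta\cdot z\}.
\]
For $k$ large, any given compact subset of $W$ lies in $\rho_k^{-1}(\Omega_t-X(t))$ for all $t\in[t_0,t_0+h_k]$. Hence $w$ is divergence free and curl free in $W$.

We now average the first relation of \eqref{resc} over $[t_0,t_0+h_k]$. By the choice of $\rho_k$, the left-hand side tends to $\dot\zeta\cdot z$. Therefore
\begin{equation}\label{top}
w(z,\zeta\cdot z)\cdot N=\dot\zeta\cdot z\qquad\text{for }z\cdot n<0 .
\end{equation}

Next let $Z=\alpha\tau+z_3e$ with $z_3<\sigma\alpha$. For $t\in[t_0,t_0+h_k]$, let $x'$ be the point of $\partial\cO$ at signed arc length $\rho_k\alpha$ from $x(t)$, and put $Z'=(\rho_k^{-1}(x'-x(t)),z_3)$. Then $Z'\to Z$ uniformly in $t$, and for $k$ large $X(t)+\rho_kZ'$ lies on the wetted part of the wall. The boundary condition at this point and at $X(t)$ gives
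\[
v_{\rho_k}(t,Z')\cdot n(x')+v(t,X(t))\cdot\frac{n(x')-n(x(t))}{\rho_k}=0 .
\]
Averaging in $t$ and letting $k\to\infty$, we obtain
\begin{equation}\label{wall}
w(\alpha\tau+z_3e)\cdot n=-\kappa u\,\alpha\qquad\text{for }z_3<\sigma\alpha .
\end{equation}

\emph{Step 3. Conclusion.} By Lemma \ref{wedge}, the relations \eqref{top} and \eqref{wall} are also satisfied by a linear field $Z\mapsto MZ$, with $M$ symmetric and $|M|\le\Lambda_1(t_0)$. By linearity they then hold for all $z$, $\alpha$ and $z_3$. From \eqref{wall} we get $Me\cdot n=0$ and $M\tau\cdot n=-\kappa u$. Taking $z=n$ in \eqref{top} yields
\[
\dot\zeta\cdot n=(Mn+mMe)\cdot(e-\sigma\tau-mn)=\kappa u\sigma+m\,(Me\cdot N-Mn\cdot n).
\]
Since $\dot m=\dot\zeta\cdot n+\kappa u\sigma$ by \eqref{frame}, this proves \eqref{e1}.
\end{proof}

\begin{prop}\label{transport}
Along the particle, either $mu^2$ never vanishes, or $\kappa u\equiv0$.
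\end{prop}

\begin{proof}
On the open set of times where $m\neq0$, the function $B=(Bm)/m$ is locally absolutely continuous. So is $u=(u+B\sigma)-B\sigma$. On that set, \eqref{e3} and \eqref{e2} read
\[
m(\dot B+g)=\kappa u^2,\qquad \dot u=-(\dot B+g)\sigma ,
\]
so that $m\dot u=-\kappa u^2\sigma$. Consequently $I=mu^2$ satisfies there
\[
\dot I=(\dot m-2\kappa u\sigma)\,u^2,\qquad |\dot I|\le C\Lambda_1|I|,
\]
by \eqref{e1}. Since $\Lambda_1\in L^1$, the function $\log|I|$ is bounded on each interval on which $I\neq0$. As $I$ is continuous, it either never vanishes or vanishes identically. In the second case $m=0$ on the open set $\{u\ne0\}$, and \eqref{e3} gives $\kappa u^2=0$ on that set.
\end{proof}

\section{Rigidity to infinite order}\label{sec3}

Let $\Gamma$ be a curved arc. Near $\Gamma$ we use the coordinates $(s,r)$, where $r$ is the signed distance to $\partial\cO$, negative in $\cO$. Then $\partial_n=\partial_r$ and
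\[
\Delta=\partial_r^2+\frac{\kappa}{1+\kappa r}\,\partial_r+\Big(\frac1{1+\kappa r}\,\partial_s\Big)^2 .
\]
We write $F=O(r^l)$ when $F/r^l$ is smooth up to $\Gamma$, in all variables including time.

\begin{lemm}\label{coef}
If $l\ge0$ and $F=r^{2l}(F_0+F_1r+O(r^2))$, where $F_0,F_1$ do not depend on $r$, then
\[
\partial_n\Delta^lF=(2l+1)!\,\Big(F_1+\frac{l\kappa}{2l+1}F_0\Big)\qquad\text{on }\Gamma .
\]
\end{lemm}

\begin{proof}
The case $l=0$ is clear. For $l\ge1$,
\[
\Delta F=2l\,r^{2l-2}\Big((2l-1)F_0+\big((2l+1)F_1+\kappa F_0\big)r+O(r^2)\Big),
\]
and the formula for $l-1$, applied to $\Delta F$, gives the formula for $l$.
\end{proof}

\begin{prop}\label{flat}
Let $(\eta,\phi)$ be a classical solution which is smooth near every point of $\Gamma$, with $a>0$ on $[0,T]\times\Gamma$. Assume that $V(0,\cdot)$ vanishes to infinite order on $\Gamma$. Then for every $t\in[0,T]$, the functions $\nabla\eta$ and $\nabla^2_{x,y}\phi$ vanish to infinite order on $\Gamma$ and on the contact line above $\Gamma$, respectively.
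\end{prop}

\begin{proof}
We use Theorem \ref{main}, whose proof in Section \ref{sec4} relies only on Section \ref{sec2}.

\emph{Step 1. A moving frame.} By Theorem \ref{main}, $V=\nabla\eta=0$ on $[0,T]\times\Gamma$. So on $\Gamma$ we have $\eta=\eta_*(t)$, $\psi=\psi_*(t)$, $B=\dot\eta_*(t)$ and $a=g+\ddot\eta_*(t)=:a(t)$. We replace $\eta$ and $\phi$ by
\[
\eta-\eta_*\qquad\text{and}\qquad\phi(t,x,y+\eta_*)-\dot\eta_*y-\psi_* .
\]
Near the contact line, the new unknowns satisfy the same equations with $g$ replaced by $a(t)$. The additive function of $t$ which appears in Bernoulli's law is zero, as one sees by evaluating on $\Gamma$. The edge is now $\Gamma\times\{0\}$, and $\eta$, $\nabla\eta$, $\phi$, $\nabla_{x,y}\phi$ vanish there.

Extend $\phi$ smoothly across the surface and set $f=\phi|_{y=0}$ and $h=\partial_y\phi|_{y=0}$. All derivatives of $\Delta_{x,y}\phi$ vanish on the edge. Hence, modulo functions vanishing to infinite order on $\Gamma$,
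\begin{equation}\label{formal}
\partial_y^{2l}\phi|_{y=0}=(-\Delta)^lf,\qquad\partial_y^{2l+1}\phi|_{y=0}=(-\Delta)^lh .
\end{equation}
Differentiating the wall condition in $y$, we deduce
\begin{equation}\label{neumann}
\partial_n\Delta^lf=\partial_n\Delta^lh=0\quad\text{on }\Gamma,\qquad l\ge0 .
\end{equation}
We shall prove by induction on $j\ge1$ that
\begin{equation}\tag{$H_j$}
\eta,\ f,\ h=O(r^{2j})\qquad\text{for all }t\in[0,T].
\end{equation}
By \eqref{formal}, this implies the proposition. The statement $(H_1)$ follows from what precedes and from \eqref{neumann} with $l=0$.

\emph{Step 2. Expansion of the equations.} Assume $(H_j)$. Taylor's formula in $y$ gives, on the surface,
\[
\partial_t\phi=\partial_tf+O(r^{4j}),\qquad V=\nabla f+O(r^{4j-1}),\qquad B=h-\eta\Delta f+O(r^{4j}).
\]
In particular $B=O(r^{2j})$. Bernoulli's law and the kinematic equation become
\begin{align}
\partial_tf+a\eta+\mez|\nabla f|^2&=O(r^{4j}),\label{b}\\
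\partial_t\eta-h+\dv(\eta\nabla f)&=O(r^{4j}).\label{k}
\end{align}
Write
\[
f=r^{2j}(S+S_1r+O(r^2)),\qquad\eta=r^{2j}(R+R_1r+O(r^2)),
\]
with coefficients depending on $(t,s)$. The hypothesis on $V(0,\cdot)$ gives $S(0,\cdot)=0$. By \eqref{neumann} and Lemma \ref{coef},
\begin{equation}\label{S1}
S_1=-\frac{j\kappa}{2j+1}\,S .
\end{equation}
Tangential derivatives contribute only $O(r^{4j})$ to the quadratic terms. Thus
\begin{align*}
|\nabla f|^2&=4j^2S^2\,r^{4j-2}(1-\kappa r)+O(r^{4j}),\\
\dv(\eta\nabla f)&=r^{4j-2}\Big(2j(4j-1)SR+\big(8j^2SR_1-2j(2j-1)\kappa SR\big)r\Big)+O(r^{4j}).
\end{align*}
Let $\cL_jF=\partial_n\Delta^{2j-1}F|_\Gamma$. Lemma \ref{coef} with $l=2j-1$ gives
\begin{equation}\label{quad}
\cL_j|\nabla f|^2=-c_j\,\kappa S^2,\qquad\cL_j\dv(\eta\nabla f)=\frac{4j-1}{j}\,c_j\,SR_1,\qquad c_j:=8j^3(4j-2)! .
\end{equation}

\emph{Step 3. The conflict of signs.} The operator $\cL_j$ has order $4j-1$, so it annihilates $O(r^{4j})$. By \eqref{neumann} it also annihilates $\partial_tf$ and $h$. Applying it to \eqref{b} and \eqref{k}, we find that $\mu=\cL_j\eta$ satisfies
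\begin{equation}\label{mu}
a\mu=\mez c_j\kappa S^2,\qquad\partial_t\mu=-\frac{4j-1}{j}\,c_j\,SR_1 .
\end{equation}
Fix $s$. In the next three displays, $O(\cdot)$ has its usual meaning for functions of $t\in[0,T]$. The coefficient of $r^{2j+1}$ in \eqref{b}, together with \eqref{S1}, gives
\[
aR_1=\frac{j\kappa}{2j+1}\,\partial_tS+O(S^2),
\]
where the remainder is present only for $j=1$. The second equation of \eqref{mu} therefore yields
\[
a\,\partial_t\mu=-\frac{4j-1}{2j+1}\,c_j\kappa\,S\,\partial_tS+O(S^2).
\]
On the other hand, differentiating the first equation of \eqref{mu} and using $a>0$ yields
\[
a\,\partial_t\mu=c_j\kappa\,S\,\partial_tS+O(S^2).
\]
Since $\kappa\ne0$, we conclude that $|\partial_t(S^2)|\le CS^2$. As $S(0)=0$, Gronwall's lemma gives $S\equiv0$.

By \eqref{S1}, $f=O(r^{2j+2})$. Since $4j\ge2j+2$, equation \eqref{b} gives $\eta=O(r^{2j+2})$, and then \eqref{k} gives $h=O(r^{2j+2})$. This is $(H_{j+1})$.
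\end{proof}

\begin{rema}
Proposition \ref{flat} applies whenever the fluid is released from rest. If the initial surface is real analytic up to the wall and not horizontal, there is therefore no smooth solution with $a>0$.
\end{rema}

\section{Proof of the main results}\label{sec4}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cap}}
Choose a small closed arc of curved points around $x_0$ on which Section \ref{sec2} applies. Let $x(t)$ be the particle with $x(t_0)=x_0$, followed forward and backward in time as long as it stays in this arc. Since $mu^2=0$ at time $t_0$, Proposition \ref{transport} gives $u\equiv0$ along it. So $x(t)=x_0$ for all $t\in[0,T]$, and $V(t,x_0)=0$.

Suppose that $m(t,x_0)\neq0$ on a time interval. There $B$ is locally absolutely continuous, and \eqref{e3} with $u=0$ gives $\dot B=-g$. If $\sigma(t,x_0)\ne0$ on a time interval, \eqref{e2} leads to the same conclusion. Both are excluded by Taylor stability. This proves Theorem \ref{main}.

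In the situation of Corollary \ref{cap} we have $m\equiv0$ along every particle near $x_0$. By \eqref{e1} and continuity, $\kappa u\sigma\equiv0$ along it. A particle passes through each point $(t,x_0)$, so the corollary follows. \qed

\subsection{Proof of Corollary \ref{coro}}
$(i)$ By Theorem \ref{main}, $V=\nabla\eta=0$ on $[0,T]\times\Gamma$, and $\nabla\psi=0$ there by \eqref{gradpsi}. So $\eta$ and $\psi$ depend only on $t$ on $\Gamma$. The same is then true of $G(\eta)\psi=\partial_t\eta$.

$(ii)$ Let $A$ be the square root of $-\Delta$ on $\cO$ with Neumann conditions, and let $\mathcal S=\bigcap_kD(A^k)\subset C^\infty(\overline\cO)$. Define
\[
P(y)=\frac{\cosh((y+H)A)}{\cosh(HA)},\qquad G_0=A\tanh(HA).
\]
For $\psi^0\in C_0^\infty(\mathcal B)\subset\mathcal S$ and $\eta^0=0$, the initial potential is $P(y)\psi^0$, and $G(0)\psi^0=G_0\psi^0$. By $(i)$, a regular solution can exist only if $\psi^0$ belongs to the closed subspace
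\[
\mathcal E=\{\psi^0\in C_0^\infty(\mathcal B): G_0\psi^0\text{ is constant on }\Gamma\}.
\]
It suffices to show that, for distinct points $x_1,\dots,x_p\in\Gamma$, the forms $\psi^0\mapsto G_0\psi^0(x_i)$ are linearly independent on $C_0^\infty(\mathcal B)$. We use the unique continuation argument which is customary for nonlocal operators; compare \cite{GSU}.

Let $\ell=\sum c_i\delta_{x_i}\in\mathcal S'$ and suppose that $G_0\ell=0$ in $\mathcal B$. The function $\Phi(\cdot,y)=P(y)\ell$ is harmonic in $\cO\times(-H,0)$ and depends smoothly on $y\in[-H,0]$ with values in $\mathcal S'$. Its Cauchy data at $y=0$ are $\ell$ and $G_0\ell$, and both vanish in $\mathcal B$. Its extension by zero to $y>0$ is thus a harmonic distribution in $\mathcal B\times(-H,1)$. By analyticity $\Phi=0$ in $\cO\times(-H,0)$, and so $\ell=0$ in $\mathcal S'$. Since $\ell$ is continuous on $D(A^2)\subset H^2(\cO)$, it vanishes on $D(A^2)$. This space contains functions with arbitrary smooth boundary values, so all the $c_i$ vanish. \qed

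\subsection{Proof of Theorem \ref{smooth}}
We decrease $T$ and choose a curved arc $\Gamma\ni x_0$ so small that the solution is smooth near every point of $\Gamma$, $a>0$ on $[0,T]\times\Gamma$, and the data are constant near $\Gamma$. By \eqref{gradpsi}, $V(0,\cdot)=0$ near $\Gamma$. So Proposition \ref{flat} applies, and
\begin{equation}\label{jets}
(\partial^\alpha_{x,y}\phi)(t,x,\eta_*(t))=0\qquad\text{for }x\in\Gamma,\ t\in[0,T],\ |\alpha|\ge2 .
\end{equation}
Lemma \ref{uc}, applied to $\phi(0,\cdot)$, shows that $\phi(0,\cdot)=by+c$ in $\Omega_0$. The condition on the bottom gives $b=0$. Hence $v(0,\cdot)=0$.

Now let $\Phi=\partial_t\phi(0,\cdot)$. This function is a locally uniform limit of harmonic difference quotients, whose even reflections across the bottom are also harmonic. So $\Phi$ is harmonic in $\Omega_0$ and satisfies $\partial_y\Phi=0$ on the bottom. Near the contact line above $\Gamma$ it is smooth and satisfies $\partial_n\Phi=0$ on the wall. By Bernoulli's law, $\Phi=-g\eta(0,\cdot)$ on $\Sigma_0$, which is constant near $\Gamma$. Differentiating \eqref{jets} in $t$ shows that $\nabla^2_{x,y}\Phi$ vanishes to infinite order on the contact line above $\Gamma$. By Lemma \ref{uc} and the condition on the bottom, $\Phi$ is constant. Hence so is $\eta(0,\cdot)$. \qed

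\subsection{Proof of Theorem \ref{small}}
We argue by contradiction. Let $(\eta_j,\phi_j)$ be solutions on $[0,j]$, with $\eps_j\to0$, which all satisfy the bound in $(a)$, or which all satisfy the hypotheses and the bound in $(b)$. Adding a constant to $\phi_j$, we may assume that $\psi_j(0)$ has mean zero. The bound in $(a)$ implies that the solution is Lipschitz and satisfies the bound in $(b)$ with a larger $K$. So the first two steps apply in both cases.

\emph{Step 1. The linear limit.} By \eqref{gradpsi} and \eqref{ww}, the functions $\eta_j/\eps_j$ and $\psi_j/\eps_j$ are uniformly Lipschitz in $(t,x)$. A subsequence converges locally uniformly on $[0,\infty)\times\overline\cO$ to a pair $(\bar\eta,\bar\psi)$. The limit satisfies $\partial_t\bar\psi=-g\bar\eta$, its initial values have mean zero, and
\begin{equation}\label{norm1}
\|\bar\eta(0)\|_{L^\infty}+\osc\bar\psi(0)=1 .
\end{equation}
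The fields $V_j/\eps_j=\nabla\psi_j/\eps_j+O(\eps_j)$ are bounded in $C^\gamma$. For each $t$ they therefore converge uniformly to $\nabla\bar\psi(t)$, and $\nabla\bar\psi(t)$ is bounded in $C^\gamma$ uniformly in $t$.

Let $\varphi$ be a Neumann eigenfunction with eigenvalue $k^2\ge0$, and let $\Phi=\varphi(x)\cosh(k(y+H))$. Green's formula in the fluid domain gives
\[
\int_\cO\partial_t\eta_j\,\Phi(x,\eta_j)\,dx=\int_\cO\psi_j\,(\partial_y\Phi-\nabla\eta_j\cdot\nabla\Phi)(x,\eta_j)\,dx .
\]
In the limit, $\frac d{dt}\int\bar\eta\varphi=k\tanh(kH)\int\bar\psi\varphi$. Hence
\[
\bar\psi(t)=\sum_\omega\Big(\cos(\omega t)\,\Pi_\omega\bar\psi(0)-\frac g\omega\sin(\omega t)\,\Pi_\omega\bar\eta(0)\Big).
\]
Here $\omega=\sqrt{gk\tanh(kH)}$ runs over the distinct positive frequencies, and $\Pi_\omega$ is the projection onto the corresponding eigenspace. Thus $\bar\psi$ is almost periodic with values in $L^2$, with time average zero. By the $C^{1,\gamma}$ bound and interpolation, it is almost periodic with values in $C^1(\overline\cO)$. In particular the limits
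\begin{equation}\label{bohr}
\Psi_\omega=\lim_{T\to\infty}\frac1T\int_0^Te^{-i\omega t}\bar\psi(t)\,dt=\frac12\Big(\Pi_\omega\bar\psi(0)+\frac{ig}\omega\Pi_\omega\bar\eta(0)\Big)
\end{equation}
exist in $C^1(\overline\cO)$. By \eqref{norm1}, it suffices to prove that every $\Psi_\omega$ vanishes.

\emph{Step 2. Proof of $(b)$.} Let $x$ be a curved point. By Theorem \ref{main}, the function $u_j(\cdot,x)$ does not change sign. Neither does its rescaled limit $\partial_\tau\bar\psi(\cdot,x)$. An almost periodic function of constant sign and mean zero vanishes identically. Therefore
\begin{equation}\label{level}
\partial_\tau\bar\psi(t,x)=0\qquad\text{for all }t\ge0\text{ and all curved points }x .
\end{equation}
By \eqref{bohr}, the same is true of $\Psi_\omega$. Under \eqref{S}, this forces $\Psi_\omega=0$.

\emph{Step 3. Proof of $(a)$.} Since $\cO$ is bounded, it has a curved arc $\Gamma$. Let $\cL=\partial_n\Delta|_\Gamma$. We flatten the domain by the map $y\mapsto y+(1+y/H)\eta_j$, which tends to the identity in $C^6$. Along a subsequence, $\eta_j/\eps_j$ and $\phi_j/\eps_j$ then converge in $C^5$ on bounded time intervals. The limit $\bar\phi$ of the potentials is harmonic in $\cO\times(-H,0)$ and satisfies the wall condition. On $\{y=0\}$ we have $\bar\phi=\bar\psi$, $\partial_y\bar\phi=\partial_t\bar\eta$ and $\partial_t\bar\phi=-g\bar\eta$.

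As in \eqref{neumann}, $\bar\phi$ and its derivatives in $(t,y)$ of order at most two satisfy
\begin{equation}\label{N2}
\partial_nF=\cL F=0\quad\text{on }\Gamma,
\end{equation}
and so do the corresponding derivatives of $\phi_j$ at points of the wall. Together with \eqref{level}, this shows that $\bar\psi$, $\bar\eta$ and $\partial_t\bar\eta$ belong to the class $\mathcal N$ of functions $f$ with $\nabla f=0$ and $\cL f=0$ on $\Gamma$. For $f,f'\in\mathcal N$ and $F$ as in \eqref{N2},
\begin{equation}\label{prod}
\cL(fF)=2\,\partial_n^2f\,\partial_nF=0,\qquad\cL(\nabla f\cdot\nabla f')=-4\kappa\,\Delta f\,\Delta f' .
\end{equation}
The first identity follows from Leibniz's rule. The second is the polarized form of the first formula of \eqref{quad} for $j=1$, where $\Delta f=2S$ on $\Gamma$; only derivatives of order at most four are involved.

Let $F_j$ be $\partial_t\phi_j$ or $\partial_y\phi_j$, and let $\bar F$ be the limit of $F_j/\eps_j$. We compute $\cL$ of the trace $F_j(t,x,\eta_j)$ by the chain rule. The term containing no derivative of $\eta_j$ vanishes by \eqref{N2}, and the terms containing at least two factors $\eta_j$ are $O(\eps_j^3)$. Hence, by \eqref{N2} and \eqref{prod},
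\[
\eps_j^{-2}\,\cL\big(F_j(t,x,\eta_j)\big)\longrightarrow\cL\big(\bar\eta\,\partial_y\bar F|_{y=0}\big)=0 .
\]
We now apply $\eps_j^{-2}\cL$ to Bernoulli's law and to the kinematic equation. By \eqref{prod}, we obtain, locally uniformly in $t$,
\begin{align*}
g\,\eps_j^{-2}\cL\eta_j&\longrightarrow-\mez\cL\big(|\nabla\bar\psi|^2+(\partial_t\bar\eta)^2\big)=2\kappa(\Delta\bar\psi)^2,\\
\eps_j^{-2}\partial_t\cL\eta_j&\longrightarrow-\cL(\nabla\bar\psi\cdot\nabla\bar\eta)=4\kappa\,\Delta\bar\psi\,\Delta\bar\eta=-\frac{2\kappa}g\,\partial_t(\Delta\bar\psi)^2 .
\end{align*}
These two limits are compatible only if $\partial_t(\Delta\bar\psi)^2=0$ on $\Gamma$. So $\Delta\bar\psi$ does not depend on $t$ on $\Gamma$.

In the present case $\nabla\bar\psi(t)$ is bounded in $C^4$ uniformly in $t$, so \eqref{bohr} holds in $C^2(\overline\cO)$. It follows that $-k^2\Psi_\omega=\Delta\Psi_\omega=0$ on $\Gamma$. The eigenfunction $\Psi_\omega$ thus has zero Cauchy data on $\Gamma$, and it vanishes identically. \qed

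\appendix

\section{Harmonic functions near an edge}\label{app}

\subsection{From the surface to the interior}
We use two standard facts about uniformly elliptic operators. The first is the interior Schauder estimate. The second is the local maximum principle up to the boundary \cite[Theorem 8.25]{GT}. It states that if $\dv(\mathsf A\nabla F)=\dv f$ in a domain $G$, with $\mathsf A$ bounded and uniformly elliptic and $F\in H^1(G)$, then for concentric balls $B_1\Subset B_2$,
\[
\sup_{G\cap B_1}|F|\le C\Big(\|F\|_{L^2(G\cap B_2)}+\sup_{\partial G\cap B_2}|F|+\|f\|_{L^\infty}\Big),
\]
with $C$ independent of $G$.

\begin{lemm}\label{lip}
Let $\eta$ and $\phi$ be $C^1$ up to the boundary and satisfy \eqref{laplace} for $t\in[0,T]$, and suppose that $(V,B)(t,\cdot)$ is $\Lambda(t)$-Lipschitz on $\overline\cO\cap\cD$, where $\cD$ is a disc centered at $x_0\in\partial\cO$. Then there are a smaller concentric disc $\cD'$ and constants $\delta,C>0$ such that $v(t,\cdot)$ is Lipschitz with constant $C(1+\Lambda(t))$ on
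\[
\{(x,y):x\in\overline\cO\cap\cD',\ \eta(t,x)-\delta\le y\le\eta(t,x)\}.
\]
\end{lemm}

\begin{proof}
Take conformal coordinates $q=(q_1,q_2)$, smooth up to the boundary, in which $\cO$ is locally the half-disc $\{|q|<1,\ q_2<0\}$ and $x_0$ is the origin. Laplace's equation becomes
\[
\Delta_q\phi+\partial_y(J\partial_y\phi)=0,\qquad J=J(q)>0,
\]
with $\partial_{q_2}\phi=0$ on $\{q_2=0\}$. Extend $\phi$, $\eta$ and $J$ evenly in $q_2$. Then $J$ is Lipschitz, $\eta$ is $K$-Lipschitz for some $K$ independent of $t$, and $\phi$ is a $C^1$ weak solution below the graph of $\eta$. The trace of $F=\nabla_{q,y}\phi$ on the graph is Lipschitz with constant $\Lambda'=C(1+\Lambda(t))$, because its only odd component vanishes at $q_2=0$. Note that affine functions solve the equation.

Let $X_1=(q^1,\eta(t,q^1))$ with $|q^1|\le\frac12$, and let $Q_\rho=\{|q|<\rho,\ |y|<(K+1)\rho\}$. Denote by $M(\rho)$ the supremum of $|F-F(X_1)|$ over the part of $X_1+Q_\rho$ below the graph. We claim that there are $\rho_0,C_0>0$, independent of $t$ and $X_1$, such that
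\begin{equation}\label{step}
M(\rho)\le\tfrac14M(2\rho)+C_0\Lambda'\rho\qquad\text{for }\rho\le\rho_0 .
\end{equation}
If not, \eqref{step} fails with $C_0=k$ for some times, points and radii $\rho_k\to0$. Set
\[
\phi_k(Z)=\frac{\phi(X_1+\rho_kZ)-\phi(X_1)-\rho_kF(X_1)\cdot Z}{\rho_kM(2\rho_k)},\qquad F_k=\nabla_Z\phi_k ,
\]
and let $G_k$ be the part of $Q_2$ below the rescaled graph. Then $|F_k|\le1$ in $G_k$ and $\sup_{G_k\cap Q_1}|F_k|>\frac14$. On the rescaled graph we have $|F_k|+|\phi_k|\le C/k$. Along a subsequence the graphs converge uniformly, and the rescaled coefficients $J_k$ converge to a constant $J_\infty>0$ with $\|\nabla J_k\|_{L^\infty}\to0$.

Let $\mathsf A_k=\operatorname{diag}(1,1,J_k)$. In $Q_2$, the distributions $\nabla(1_{G_k}\phi_k)-1_{G_k}F_k$ and $\dv(\mathsf A_k1_{G_k}F_k)$ are measures of mass $O(1/k)$. So any weak limit of $1_{G_k}\phi_k$ is annihilated by $\Delta_q+J_\infty\partial_y^2$ in $Q_2$. It vanishes on the open set $\{y>K|q|\}$, hence everywhere by analyticity. By the interior estimates and the bound $|F_k|\le1$, it follows that $\|F_k\|_{L^2(G_k)}\to0$.

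Each component of $F_k$ satisfies
\[
\dv(\mathsf A_k\nabla F_{k,i})=-\partial_y(\partial_iJ_k\,\partial_y\phi_k).
\]
We apply the local maximum principle below a slightly lowered graph, where $F_k$ is in $H^1$, and then let the shift tend to zero. This gives $\sup_{G_k\cap Q_1}|F_k|\to0$, a contradiction. So \eqref{step} holds.

Iterating \eqref{step} gives $M(\rho)\le C(1+\Lambda(t))\rho$ for $\rho\le\rho_0$. Consider a point at a small vertical distance $d$ below $X_1$. We apply the interior Schauder estimate to $\phi$ minus its tangent affine function at $X_1$, on a ball of radius comparable to $d$ around this point. This gives $|\nabla F|\le C(1+\Lambda(t))$ there. The lemma follows, since the region below a Lipschitz graph is quasiconvex.
\end{proof}

\subsection{Lipschitz fields in a wedge}

\begin{lemm}\label{wedge}
Let $W=\{Z\in\xR^3: Z\cdot n_1<0,\ Z\cdot n_2<0\}$, where $n_1,n_2$ are independent, and let $W_i=\overline W\cap n_i^\perp$ be its faces. Let $w:\overline W\to\xR^3$ be $L$-Lipschitz, divergence free and curl free, with $w(0)=0$. Assume that $w\cdot n_i$ coincides on $W_i$ with a linear form $\ell_i$, for $i=1,2$. Then there is a symmetric matrix $M$ with $|M|\le L$ such that $MZ\cdot n_i=\ell_i(Z)$ on $W_i$, for $i=1,2$.
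\end{lemm}

\begin{proof}
The set $\mathcal K$ of all fields satisfying these assumptions, with the same $L$ and $\ell_i$, is nonempty, convex and compact for locally uniform convergence. Let $E$ be a unit vector along the edge. The continuous affine maps
\[
T_hw=w(\cdot+hE)-w(hE),\qquad D_\rho w=\rho^{-1}w(\rho\,\cdot)\qquad(h\in\xR,\ \rho>0)
\]
preserve $\mathcal K$. By the Markov--Kakutani theorem, the commuting maps $T_h$ have a nonempty compact convex set of common fixed points. This set is preserved by the $D_\rho$, since $T_hD_\rho=D_\rho T_{\rho h}$. A second application of the theorem gives $w\in\mathcal K$ which is fixed by all $T_h$ and all $D_\rho$.

The entries of $\nabla w$ are then harmonic functions which depend only on the polar angle $\theta$ around the edge. Hence $\partial_jw_i=M_{ij}+\theta M'_{ij}$ for two constant matrices $M,M'$. The identity $\partial_k\partial_jw_i=\partial_j\partial_kw_i$ says that each row of $M'$ is parallel to $\nabla\theta$ at every point of $W$. As the direction of $\nabla\theta$ is not constant, $M'=0$. So $w(Z)=MZ$, and $M$ is symmetric because $w$ is curl free.
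\end{proof}

\subsection{Unique continuation from the contact line}

\begin{lemm}\label{uc}
Suppose that $\eta(0,\cdot)$ is equal to a constant $\eta_*$ near $x_0\in\partial\cO$, and let $\Phi$ be harmonic in $\Omega_0$. Assume that, near $(x_0,\eta_*)$, the function $\Phi$ is smooth up to the boundary, is constant on the surface and satisfies $\partial_n\Phi=0$ on the wall, and that $\nabla^2_{x,y}\Phi$ vanishes to infinite order on the contact line. Then $\Phi=by+c$ in $\Omega_0$ for two constants $b,c$.
\end{lemm}

\begin{proof}
We may take $\eta_*=0$. Near $x_0$, the derivative $\partial_y\Phi$ is constant on the contact line. After subtracting a function $by+c$, we may therefore assume that $\Phi$ vanishes on the surface near $x_0$ and that all the $\partial_y^k\Phi$ vanish on the contact line near $x_0$.

By odd reflection in $y$, the function $\Phi$ is harmonic in a cylinder $(\cO\cap\cD)\times(-\delta,\delta)$, where $\cD$ is a small disc around $x_0$, and it satisfies the Neumann condition on the wall. The same holds for every $\partial_y^k\Phi$. Caccioppoli's inequality on $k+1$ nested cylinders bounds the $H^1$ norm of $\partial_y^k\Phi$ on a fixed smaller cylinder by $C^{k+1}k!$. So, for a small arc $\Gamma'\ni x_0$, the map $y\mapsto\Phi(\cdot,y)|_{\Gamma'}$ is analytic near $y=0$ with values in $L^2(\Gamma')$. Its Taylor series is zero.

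Thus $\Phi$ and $\partial_n\Phi$ both vanish on an open piece of the wall. The extension of $\Phi$ by zero across this piece is harmonic. Since $\Omega_0$ is connected, $\Phi=0$.
\end{proof}

\end{document}
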